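\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\varepsilon}
\renewcommand{\b}{\beta}
\newcommand{\bL}{\beta_{L^2}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\kU}{\mathscr U}
\newcommand{\hh}{\mathfrak h}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Stable fluctuations beyond the $L^2$-region for SHE and KPZ equation in dimension $d\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

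\begin{document}
\maketitle

\begin{abstract}
Cosco, Nakajima and Nakashima proved that the mollified stochastic heat equation (SHE) and KPZ equation in dimension $d\ge3$ have Edwards--Wilkinson fluctuations when $\b<\bL$. We find the scaling limit on the rest of the sub-critical phase. For every $\b\in(\bL,\b_c)$ it is a heat equation driven by a totally skewed stable noise, whose index $p\in(1+\frac2d,2)$ is the moment exponent of the associated polymer. At $\bL$ it is Gaussian, with a logarithmic correction to the scaling. The convergence is joint in time, for general and for stationary initial data. On the way we prove that the polymer partition function has an exact power tail throughout weak disorder, and that $\bL<\b_c$ for this model.
\end{abstract}

\section{Introduction}
This section gives the background. The theorems themselves are in Section~\ref{sec:results}.

\subsection{The mollified SHE and KPZ equation}
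Let $d\ge3$ and let $\xi$ be a white noise on $\R\times\R^d$. Fix a smooth, symmetric, compactly supported $\phi\ge0$ with integral one. Put $V=\phi\star\phi$, and let $\xi_\e$ be the convolution in space of $\xi$ with $\e^{-d}\phi(\cdot/\e)$. We study the It\^o equation
\begin{equation}\label{she}
\partial_tu_\e=\tfrac12\Delta u_\e+\b\e^{\frac{d-2}2}u_\e\xi_\e,\qquad u_\e(0,\cdot)=u_0,
\end{equation}
and $h_\e=\log u_\e$, which solves the mollified KPZ equation. We write $\bar u$ for the solution of the heat equation started from $u_0$. When $u_0\equiv1$, the field $u_\e(t,\cdot)$ has the law of $Z_{t/\e^2}(\cdot/\e)$. Here $Z_t$ is the partition function of a Brownian polymer:
\[
Z_t(x)=\mathrm E_x[\Phi_{0,t}],\qquad
\Phi_{s,t}=\exp\Big(\b\int_s^t\!\!\int\phi(y-B_v)\,\xi(\mathrm dv,\mathrm dy)-\tfrac12\b^2V(0)(t-s)\Big).
\]

\subsection{Weak disorder and the moment exponent}
The martingale $Z_t(x)$ has a limit $Z(x)$. \emph{Weak disorder} means that $Z(x)>0$ almost surely, or equivalently that the martingale is uniformly integrable. It holds below a threshold $\b_c>0$ and fails above it \cite{MSZ}. We set
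\[
p=p(\b)=\sup\{q\ge1:\ \sup\nolimits_t\E Z_t(0)^q<\infty\},
\]
and we let $\bL\le\b_c$ be the threshold for boundedness in $L^2$.

\subsection{Presentation of the results}
Following work at small $\b$ \cite{GRZ,MU,DGRZ}, Cosco, Nakajima and Nakashima \cite{CNN} showed that $\e^{1-d/2}(u_\e-\bar u)$ and $\e^{1-d/2}(h_\e-\E h_\e)$ have Gaussian limits for all $\b<\bL$. Lygkonis and Zygouras \cite{LZ} treated the lattice polymer. The limiting variance diverges at $\bL$, and \cite{CNN} leaves open what happens on $[\bL,\b_c)$.

Later progress on this interval concerns the lattice model. Junk \cite{J1} found the size of the fluctuations up to a factor $\e^{o(1)}$, proved that $p\ge1+2/d$, and suggested a stable limit. Junk and Lacoin \cite{JL2} proved $\P(Z>u)\asymp u^{-p}$ and removed the boundedness assumption of \cite{J1}. They list the exact order of the fluctuations and the scaling limit as open. Junk and Nakajima \cite{JN} showed that SHE and KPZ have the same fluctuations. The common limit is believed to solve a heat equation with stable noise; see the survey \cite{CSZ}. Local limit theorems beyond $\bL$ are proved in \cite{J2,JL3}.

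We prove this conjecture for \eqref{she} on all of $(\bL,\b_c)$, with a pure power as normalization, and we also settle the point $\bL$. Together with \cite{CNN}, this gives the fluctuations for every $\b<\b_c$.

There are two main new steps. The first is a comparison principle, of boundary Harnack type, for convex harmonic functions of the measure-valued process defined by the SHE. It yields $\P(Z>u)\sim cu^{-p}$, an analogue of the Kesten--Goldie theorem \cite{Ke,Go}. The second is an exact formula for the Laplace transform of the fluctuations, which we localize with the FKG inequality.

\subsection{Additional comments}
Several lattice results have to be proved again in the continuum, and we borrow from their proofs. Sections~\ref{sec:local} and~\ref{sec:order} follow the scheme of \cite{JL2}, which combines sub- and supermultiplicativity with localization, and they use the exceptional sites of \cite{J1}. Lemma~\ref{lem:crit} is in the spirit of \cite{J2,JL3}. The use of hypercontractivity and the continuity of $p$ go back to \cite{J2}, and the value of $p$ at $\b_c$ to \cite{JL1}. Proposition~\ref{prop:kpz} is the continuum counterpart of \cite{JN}. On the lattice, $\bL<\b_c$ is obtained from pinning models \cite{BS,BT,JL1}. Our proof is different, and for $d=3$ it uses the Efimov effect.

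We do not determine the fluctuations at $\b=\b_c$. Our theorem cannot hold there as stated. The exponent in its normalization tends to $0$ as $\b\uparrow\b_c$, while in weak disorder $u_\e-\bar u$ tends weakly to $0$ by the law of large numbers of \cite{CNN}.

\section{Statement of the results}\label{sec:results}
\subsection{On the partition function}
\begin{theorem}[Moment exponent]\label{th:p}
We have $\bL<\b_c<\infty$. On $[\bL,\b_c)$ the function $p$ is continuous and strictly decreasing, with $p(\bL)=2$ and $p(\b)\to1+2/d$ as $\b\uparrow\b_c$.
\end{theorem}

\begin{theorem}[Exact tail]\label{th:tail}
Let $\b>0$ be in weak disorder. Then $1+2/d\le p<\infty$. For every finite measure $\mu\ne0$, the quantity $u^p\,\P(\int Z\dd\mu>u)$ has a limit in $(0,\infty)$ as $u\to\infty$.
\end{theorem}

\subsection{On the fluctuations for SHE}
For $\b\in[\bL,\b_c)$ put
\[
\lambda_\e=\e^{\frac{d+2}p-d}\quad\text{if }\b>\bL,\qquad
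\lambda_\e=\e^{1-\frac d2}|\log\e|^{-1/2}\quad\text{if }\b=\bL.
\]
Let $\sigma=\sigma(\b)\in(0,\infty)$ be the constant of Proposition~\ref{prop:sigma}. Let $L$ be the L\'evy white noise on $\R\times\R^d$ such that
\[
\E\exp\Big(-\int g\dd L\Big)=\exp\Big(\sigma\iint g(s,y)^p\dd s\dd y\Big),\qquad g\ge0.
\]
For $p<2$ it is centered and $p$-stable, with positive jumps only. For $p=2$ it is Gaussian. Let $P_t$ be the heat semigroup, with kernel $\rho_t$. Let $u_\e^{stat}$ be the stationary solution of \eqref{she}, obtained by starting from $1$ at time $-\infty$.

\begin{theorem}\label{th:she}
Let $\b\in[\bL,\b_c)$ and let $u_0$ be bounded and continuous. As $\e\to0$, jointly for finitely many $t\ge0$ and $f\in C_c(\R^d)$,
\begin{equation}\label{main}
\lambda_\e\int f(x)\big(u_\e(t,x)-\bar u(t,x)\big)\dd x\ \xrightarrow{(d)}\ \la f,\kU(t)\ra:=\int_0^t\!\!\int P_{t-s}f(y)\,\bar u(s,y)\,L(\mathrm ds,\mathrm dy).
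\end{equation}
Thus $\partial_t\kU=\frac12\Delta\kU+\bar uL$ and $\kU(0)=0$. The same holds for $u_\e^{stat}$, with $\bar u\equiv1$ and the time integral taken over $(-\infty,t]$.
\end{theorem}

\subsection{On the fluctuations for the KPZ equation}
\begin{theorem}\label{th:kpz}
Assume in addition that $\inf u_0>0$. Then, in the same sense,
\[
\lambda_\e\int f(x)\big(h_\e(t,x)-\E h_\e(t,x)\big)\dd x\ \xrightarrow{(d)}\ \la f,\mathscr V(t)\ra,\qquad\mathscr V=\kU/\bar u.
\]
Thus $\partial_t\mathscr V=\frac12\Delta\mathscr V+\nabla\log\bar u\cdot\nabla\mathscr V+L$. The same holds for $\log u_\e^{stat}$.
\end{theorem}

In particular, $\lambda_\e(Z(\cdot/\e)-1)$ and $\lambda_\e(\log Z(\cdot/\e)-\E\log Z(0))$ both converge to the field $f\mapsto\int_0^\infty\!\int P_sf\dd L$. For $\b>\bL$ this is a stable analogue of the Gaussian free field.

\paragraph{Structure of the article}
Theorems~\ref{th:tail}, \ref{th:she} and~\ref{th:kpz} are proved in Sections~\ref{sec:tail}, \ref{sec:she} and~\ref{sec:kpz}. Theorem~\ref{th:p} is proved in the appendix, using only Sections~\ref{sec:tail} and~\ref{sec:Lq}.

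\paragraph{Some notations}
\begin{itemize}
\item $\cZ_{s,t}(x,y)=\rho_{t-s}(x-y)\mathrm E_{s,x}^{t,y}[\Phi_{s,t}]$ is the point-to-point kernel. For a finite measure $\mu$ of mass $|\mu|$, put $X_t=X_t^\mu=\mu\cZ_{0,t}$ and $M_t=|X_t|$, and let $\tau_u=\inf\{t:M_t\ge u\}$. We identify measures with their densities.
\item $C_z=z+[0,1)^d$ for $z\in\mathbb Z^d$, and $m(\mu)=\max_z\mu(C_z)$. We write $\one_z$ for the indicator of $C_z$, and $\one=\one_0$.
\item $B_K=B(0,K)$ is the Euclidean ball. We fix $K_0$ with $\operatorname{supp}\phi\subset B_{K_0}$, and put $\phi_y=\phi(\cdot-y)$.
\item The constants $c,C$ may change from line to line.
\end{itemize}

We use the following standard facts; see for instance \cite{COTX} for the kernel. It satisfies the Chapman--Kolmogorov relation, and its law is invariant under translations and time reversal. The process $X$ is strong Markov. The process $M$ is a continuous martingale with bracket $\b^2\int_0^t\!\int\la\phi_y,X_s\ra^2\dd y\dd s$. In weak disorder $M_t\to\la\mu,Z\ra$ in $L^1$.

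For $t\in[1,2]$ the field $\cZ_{0,t}(x,y)/\rho_t(x-y)$ is positive, continuous and, by shear invariance, stationary in $(x,y)$. Its local suprema have all moments, by Kolmogorov's criterion. So do those of its inverse, by Jensen's inequality. Hence there is $\kappa\in(0,1]$, locally uniform in $\b$, such that
\begin{equation}\label{harnack}
\P\big(X_t^\mu\ge\kappa\mu(C_z)\one_z\big)\ge\tfrac12,\qquad t\in[1,2].
\end{equation}
Also $X_1^{\delta_0}\le\sum_z\Xi_z\one_z$, where $\Xi=\sum_z\Xi_z$ has all moments. By Jensen's inequality, for convex nondecreasing $\psi$,
\begin{equation}\label{convex}
\E\psi(M_t^\mu)\le\E\psi(|\mu|Z_t(0))\le\E\psi(|\mu|\,\Xi\,M_t^{\one}),
\end{equation}
where on the right $\Xi$ is independent of $M^{\one}$.

Finally, since $\phi\ge0$, any mixture of the weights $\Phi(B)$ with nonnegative coefficients is an increasing function of the noise. The FKG inequality therefore applies to monotone functions of such mixtures. It also applies conditionally on the noise in a given region. (Discretize the noise and use Harris's inequality.)

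\section{Proof of the tail asymptotics}\label{sec:tail}
\subsection{Growth of the local mass}\label{sec:local}
Here $\b>0$ is arbitrary. Let $\pi(u)=\P(\sup_{n\in\mathbb N}m(X_n^{\one})>u)$. Then $\pi(u)\le1/u$, and $\pi(u)>0$ by the Cameron--Martin theorem. The Markov property and \eqref{harnack} give $\pi(\kappa uv)\ge\frac12\pi(u)\pi(v)$. So $b(u)=\frac12\pi(u/\kappa)$ is supermultiplicative, and
\[
r=r(\b):=\inf_{u>1}\frac{\log(1/b(u))}{\log u}=\lim_{u\to\infty}\frac{\log(1/\pi(u))}{\log u}\in[1,\infty).
\]
Using \eqref{harnack} once more to pass to an integer time, we get for every stopping time $\tau$
\begin{equation}\label{loctail}
\P\big(\tau<\infty,\ m(X_\tau^{\one})>u\big)\le Cu^{-r}.
\end{equation}
We have $M_n\le C(1+An)^dm(X_n)+X_n(B_{An}^c)$. For $A$ large, the last term is bounded in any given $L^q$, by Jensen's inequality over the path. Hence
\begin{equation}\label{poly}
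\|M_n^{\one}\|_q\le C(1+n)^d\qquad(q<r).
\end{equation}

\begin{lemma}\label{lem:attempt}
Let $r'>r$. There are $c,C>0$ with the following property. Suppose that $\mu(C_z)\ge x$ and $y\ge x$, and put $\ell=C\log(2y/x)$. Then there is an event of probability at least $c(x/y)^{r'}$, depending only on the noise in $[0,\ell]\times B(z,\ell)$, on which $m(X_n^\mu)\ge y$ for some integer $n\le\ell$.
\end{lemma}
\begin{proof}
Choose $u>1$ with $b(u)>u^{-r'}$. By \eqref{harnack} and monotone convergence, there are $n_0$ and $\eta>0$ such that $\P(\max_{n\le n_0}m(X_n^\nu)>u+\eta)\ge u^{-r'}+\eta$ for every probability measure $\nu$ on $C_0$. Now discard the paths that leave a large ball before time $n_0$. By Markov's inequality, this removes mass at most $\eta$ at all integer times $n\le n_0$, with probability at least $1-\eta$. So the local mass can be multiplied by $u$, in bounded time and space, with probability at least $u^{-r'}$. Repeat this $\lceil\log_u(y/x)\rceil$ times.
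\end{proof}

The lemma shows that $\|M_n^{\one}\|_q$ grows exponentially for $q>r$. In particular $p\le r$.

\begin{lemma}\label{lem:many}
Let $r'>r$ and $A>0$. For all large $t$, all $\mu$ and all $y\ge|\mu|$,
\[
\P\Big(\sum_{n\le t}\sum_zX_n(C_z)^{r'}>y^{r'}(\log t)^{d+4}\Big)\le\P\big(\sup\nolimits_nm(X_n)\ge y\big)+t^{-A}.
\]
\end{lemma}
\begin{proof}
The pairs $(n,z)$ with $X_n(C_z)<yt^{-A'}$ contribute at most $(yt^{-A'})^{r'-1}\sum_{n\le t}M_n$. For $A'$ large, this is at most $y^{r'}$ with probability at least $1-t^{-A}/2$.

From each other pair with $X_n(C_z)<y$, attempt to reach the local mass $y$ as in Lemma~\ref{lem:attempt}. We may use a common integer $\ell=O(\log t)$. Sort the pairs into classes by their residues modulo $3\ell$. Within a class, simultaneous attempts use disjoint parts of the noise, and they end before the next ones begin. So the probability that all attempts of a class fail, while their conditional success probabilities sum to more than $(\log t)^2$, is at most $e^{-(\log t)^2}$. If $\sup_nm(X_n)<y$, then all attempts fail. Sum over the $(3\ell)^{d+1}$ classes.
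\end{proof}

\subsection{The order of the tail}\label{sec:order}
For the rest of Section~\ref{sec:tail}, weak disorder holds. Call $\mu$ \emph{$\delta$-localized} if $m(\mu)>\delta|\mu|$. Then
\begin{equation}\label{dust}
\eta(\delta):=\sup\{\P(\tau_{2|\mu|}<\infty):\ \mu\text{ is not $\delta$-localized}\}\longrightarrow0\qquad(\delta\to0).
\end{equation}
Indeed, if $|\mu|=1$, the probability is at most $\E|\la\mu,Z\ra-1|$ by Doob's inequality. Approximate $Z$ in $L^1$ by a bounded stationary field $Z'$ with finite range of dependence, and note that $\operatorname{Var}\la\mu,Z'\ra\le Cm(\mu)$.

Let $s\ge|\mu|$, and put $s_j=2^{-j}s$ and $J=\lfloor\log_2(s/|\mu|)\rfloor$. Decomposing according to the last level $s_j$ at which the process is localized, we find
\begin{equation}\label{last}
\P(\tau_s<\infty)\le\eta(\delta)^J+\sum_{j=1}^J\eta(\delta)^{j-1}\,\P\big(\tau_{s_j}<\infty,\ X_{\tau_{s_j}}\text{ is $\delta$-localized}\big).
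\end{equation}

\begin{proposition}\label{prop:order}
We have $p=r\ge1+2/d$. The function $G(\mu)=\E(\la\mu,Z\ra-1)_+$ satisfies $G(\mu)\le C|\mu|^p$, and $G(\mu)\ge c\,m(\mu)^p$ when $|\mu|\le1$. Moreover,
\begin{equation}\label{tail}
\P\big(\sup\nolimits_tM_t^\mu\ge u\big)\le C(|\mu|/u)^p.
\end{equation}
\end{proposition}
\begin{proof}
Take $\mu=\one$ and $\eta(\delta)\le2^{-r-1}$ in \eqref{last}. Then \eqref{loctail} gives $\P(\tau_s<\infty)\le Cs^{-r}$. By \eqref{convex}, $p\ge r$, and so $p=r$.

Next let $\mu$ be Lebesgue measure on $[0,R]^d$. The variables $M_n/R^d$ are uniformly integrable by \eqref{convex}, and $\E X_n(B_{CR})\ge R^d/2$ for $n\le R^2$. So, with probability at least $c_0>0$, we have $X_n(B_{CR})\ge cR^d$ for at least $cR^2$ integers $n\le R^2$. On this event, the sum in Lemma~\ref{lem:many} with $t=R^2$ is at least $cR^{d+2}$, by Jensen's inequality. Take $y=2R^d/c_0$, so that $\P(\sup_nm(X_n)\ge y)\le c_0/2$. The lemma gives $R^{d+2}\le CR^{dr'}(\log R)^{d+4}$ for every $r'>r$. Hence $r\ge1+2/d$.

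Integrating the tail bound gives $G(\lambda\one)\le C\lambda^p$, and \eqref{convex} extends this to all $\mu$. Doob's inequality then gives \eqref{tail}.

For the lower bound take $\mu=\one$. The Markov property at $\tau_u$ and \eqref{convex} give
\[
\E M_t^q\le u^q+\P(\tau_u<\infty)\,u^q\,\E\Xi^q\;\E M_t^q.
\]
If $\P(\tau_u<\infty)u^p\E\Xi^p<1$, then $M$ would be bounded in $L^q$ for some $q>p$. So $\P(\tau_u<\infty)\ge cu^{-p}$ for $u>1$. Hence $G(\lambda\one)\ge\P(\tau_{2/\lambda}<\infty)\ge c\lambda^p$ for $\lambda\le1$. Finally, $G(\mu)=\E G(X_1^\mu)\ge\frac12G(\kappa m(\mu)\one)$.
\end{proof}

\subsection{Comparison of harmonic functions}
Let $\cH$ be the set of convex, nondecreasing, translation invariant functions $F\ge0$ of a finite measure that satisfy the following.
\begin{itemize}
\item[(H1)] $F(\mu)\le C|\mu|^p$, and $F(\mu)\ge c\,m(\mu)^p$ when $|\mu|\le1$.
\item[(H2)] $F(\mu)=\E F(X_t^\mu)$ for all $t$. For some $s_0\in(0,1]$, we have $F(\mu)=\E[F(X_{\tau_s});\tau_s<\infty]$ whenever $|\mu|\le s\le s_0$.
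\end{itemize}
For each $\lambda>0$, the function $G(\lambda\,\cdot)$ belongs to $\cH$. If $F\in\cH$, $k\ge1$ and $|\mu|\le s\le s_0$, then
\begin{equation}\label{two}
cF(\mu)\le s^p\,\P(\tau_s<\infty)\le C_kF(\mu)+C_ks^p(|\mu|/s)^k.
\end{equation}
The first inequality is immediate. For the second, use \eqref{last} with $\eta(\delta)\le2^{-k-p}$, and note that its $j$th probability is at most $CF(\mu)(\delta s_j)^{-p}$.

Each $F\in\cH$ is also Lipschitz in total variation:
\begin{equation}\label{lip}
|F(\mu)-F(\mu')|\le C(|\mu|+|\mu'|)^{p-1}\|\mu-\mu'\|_{TV}.
\end{equation}
Indeed, write the variation of $\mu-\mu'$ as $t\nu$, with $|\nu|=|\mu|+|\mu'|$ and $t\le1$. Then $F(\mu')\le F(\mu+t\nu)\le F(\mu)+tF(\mu+\nu)$.

The next lemma steers any localized state to an approximate point mass of prescribed size.

\begin{lemma}\label{lem:steer}
Let $F_1,F_2\in\cH$ and $\delta,\theta>0$. There are $\Lambda,T,c>0$ such that, for every $\delta$-localized $\nu$ and with $s=\Lambda|\nu|$,
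\[
\P\big(|F_i(X_T^\nu)-F_i(s\delta_0)|\le\theta s^p\text{ for }i=1,2\big)\ge c.
\]
\end{lemma}
\begin{proof}
As $y\to0$, $\|X_1^{\delta_y}-X_1^{\delta_0}\|_{TV}$ tends to $0$ in every $L^q$. Combine this with \eqref{lip} and $F_i(\mu)=\E F_i(X_1^\mu)$. We find $\zeta>0$, independent of $s$, such that $|F_i(\mu)-F_i(s\delta_0)|\le\theta s^p$ whenever, for some $x$,
\begin{equation}\label{target}
|\mu(B(x,\zeta))-s|\le\zeta s\quad\text{and}\quad\mu(B(x,\zeta)^c)\le\zeta s.
\end{equation}
It remains to reach \eqref{target}. By linearity we may take $|\nu|=1$.

The function $V$ has a strict global maximum at $0$. So there is $\zeta'>0$ with $v_1:=\min_{B_{\zeta'}}V>v_2:=\sup_{B_{\zeta/2}^c}V$. Since $\nu$ is localized, some $x$ satisfies $\nu(B(x,\zeta'))\ge c_1=c_1(\delta,\zeta')$. Choose $\lambda$ so that $\nu'=e^{\lambda V(\cdot-x)}\nu$ has mass $\Lambda$. Then
\[
\frac{\log\Lambda}{V(0)}\le\lambda\le\frac{\log(\Lambda/c_1)}{v_1},\qquad
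\nu'(B(x,\zeta/2)^c)\le\Lambda e^{-\lambda(v_1-v_2)}/c_1.
\]
Fix $\Lambda$ so large that the last bound is at most $\zeta\Lambda/2$.

Now shift the noise on $[0,T]$ by $\lambda\phi_x/(\b T)$. This multiplies the weight of a path by $\exp(\frac\lambda T\int_0^TV(B_t-x)\dd t)$. As $T\to0$, we have $\E|\Phi_{0,T}-1|\to0$ and $\sup_{t\le T}|B_t-B_0|\to0$, uniformly in the starting point. So for small $T$, uniformly in $\nu$, the shifted $X_T$ satisfies \eqref{target} with probability at least $1/2$. By the Cameron--Martin formula and Cauchy--Schwarz, the unshifted probability is at least $\frac14\exp(-\lambda^2V(0)/(\b^2T))$.
\end{proof}

\begin{proposition}\label{prop:bhp}
Let $F_1,F_2\in\cH$. There is $c_*\in(0,\infty)$ such that, for all $\eta>0$ and $k\ge1$,
\[
|F_1(\mu)-c_*F_2(\mu)|\le\eta F_2(\mu)+|\mu|^k\qquad\text{whenever $|\mu|$ is small enough.}
\]
\end{proposition}
\begin{proof}
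All $o(\cdot)$ terms are uniform as the mass tends to $0$. Let $c_*$ be the supremum of the $c\ge0$ with $F_1-cF_2\ge-o(|\mu|^p)$. By (H1), $c_*$ is finite and $D=F_1-c_*F_2\ge-o(|\mu|^p)$.

We claim that $D(s\delta_0)=o(s^p)$. If not, $D(s\delta_0)\ge\theta s^p$ along a sequence $s\to0$, for some $\theta>0$. Let $\delta>0$, to be chosen below. Apply Lemma~\ref{lem:steer} with tolerance $\theta/(2+2c_*)$. Let $s$ be far along the sequence, put $s'=s/\Lambda$, and consider measures $\nu$ of mass $s'$.

If $\nu$ is $\delta$-localized, then
\[
D(\nu)=\E D(X_T^\nu)\ge c\theta s^p/2-o(s^p)\ge\theta'F_2(\nu),
\]
with $\theta'>0$ independent of $s$. Here we used that $M_T^\nu/|\nu|$ has bounded moments. If $\nu$ is not $\delta$-localized, then $D(\nu)\ge-o(s'^p)$, and $F_2(\nu)\le C\eta(\delta)s'^p$ by \eqref{dust} and \eqref{two}. In both cases, once $s$ is small,
\[
D(\nu)-\theta'F_2(\nu)\ge-C\theta'(\eta(\delta)+\delta)s'^p,
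\]
with $C$ independent of $\delta$.

Insert this in (H2) at level $s'$, and use \eqref{two} with $k=p+1$. For $|\mu|\le s'$ we get
\[
D(\mu)\ge\theta'\big(1-CC_{p+1}(\eta(\delta)+\delta)\big)F_2(\mu)-O(|\mu|^{p+1}).
\]
For small $\delta$ this contradicts the definition of $c_*$. The claim follows.

Thus $c_*=\lim_{s\to0}F_1(s\delta_0)/F_2(s\delta_0)$, which is positive by (H1). Exchanging $F_1$ and $F_2$ gives $F_2-F_1/c_*\ge-o(|\mu|^p)$. Hence $D=o(|\mu|^p)$. By (H2), $|D(\mu)|\le o_s(1)\,s^p\,\P(\tau_s<\infty)$ for $|\mu|\le s$. Apply \eqref{two} with $k+1$ in place of $k$, and fix $s$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:tail}]
By Proposition~\ref{prop:bhp}, $G(v\mu)=c_*(v)G(\mu)+o(|\mu|^p)$ for each $v>0$. Iterating along the measures $v^{\pm n}\delta_0$ and using (H1) shows that $c_*(v)=v^p$.

The functions $\lambda^{-p}G(\lambda\,\cdot)$, $\lambda\le1$, satisfy (H1), (H2) and \eqref{lip} with the same constants. Since $L^1(\R^d)$ is separable, they converge on all densities along some sequence $\lambda\to0$. Since $X_1^\mu$ is a density, (H2) extends the convergence to all measures. By dominated convergence the limit $\hh$ lies in $\cH$, and $\hh(v\mu)=v^p\hh(\mu)$.

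Apply Proposition~\ref{prop:bhp} to $G$ and $\hh$. The constant must be $1$, by the definition of $\hh$. So, for all $\eta>0$ and $k\ge1$,
\begin{equation}\label{Gh}
|G(\mu)-\hh(\mu)|\le\eta\hh(\mu)+|\mu|^k\qquad\text{whenever $|\mu|$ is small enough.}
\end{equation}
In particular, $\E(\la\mu,Z\ra-u)_+=uG(\mu/u)\sim\hh(\mu)u^{1-p}$. The monotone density theorem gives $\P(\la\mu,Z\ra>u)\sim(p-1)\hh(\mu)u^{-p}$.
\end{proof}

\section{Proofs of the limits for SHE}\label{sec:she}
\subsection{Heuristics}
Put $R=1/\e$ and use microscopic units. The solution occasionally produces a local burst of mass. Bursts larger than $v$ occur at a rate of order $v^{-p}$ per unit of space-time. In a box of volume $R^{d+2}$, the largest ones have size $R^{(d+2)/p}$. They are short on the scale $R^2$, and afterwards their mass follows the heat flow. They become the jumps of $L$.

The proof does not isolate the bursts. It\^o's formula writes the logarithm of a Laplace transform as a space-time integral of tilted second moments; see \eqref{ito}. We show that the tilt acts only locally, and we evaluate the resulting local quantity with \eqref{Gh}.

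\subsection{Estimates in $L^q$}\label{sec:Lq}
Here $\b>0$ is arbitrary, $q\in(1+2/d,2]$, and $\gamma=d(q-1)/2>1$. For a signed measure $\mu$, let $[\mu](z)$ be the integral of $e_z=e^{-|\cdot-z|}$ against the variation of $\mu$. We have $[P_t\mu]\le P_t[\mu]$. For a probability measure, $\int[P_j\mu]^q\le C(1+j)^{-\gamma}$.

\begin{lemma}\label{lem:mart}
Let $0=t_0<\dots<t_n=T$ have steps in $[1,2]$. Let $\mu$ and $k$ be signed measures, one finite and the other finite or with bounded density. Then
\begin{equation}\label{mart}
\E\big|\la\mu,(\cZ_{0,T}-P_T)k\ra\big|^q\le C\sum_{j<n}\int\E[X_{t_j}^\mu](z)^q\,[P_{T-t_{j+1}}k](z)^q\dd z,
\end{equation}
with $C$ locally uniform in $\b$.
\end{lemma}
\begin{proof}
Let $t\in[1,2]$. The covariance of $\cZ_{0,t}(x,y)$ and $\cZ_{0,t}(x',y')$ is at most $C\rho_t(x-y)\rho_t(x'-y')$ times the probability that two bridges come within distance $2K_0$. It is therefore at most
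\[
Ce^{-c(|x-y|^2+|x'-y'|^2+|x-x'|^2)}\le C\int e_z(x)e_z(y)e_z(x')e_z(y')\dd z.
\]
So the variance of $\la\mu,\cZ_{0,t}k\ra$ is at most $C\int[\mu]^2[k]^2$. The logarithm of $[\mu][k]$ is Lipschitz, so its $L^2$ norm is at most a constant times its $L^q$ norm. This proves \eqref{mart} for one step.

For several steps, apply it conditionally to the increments of the martingale $\la X_{t_j},P_{T-t_j}k\ra$. Then use the von Bahr--Esseen inequality $\E|\sum d_j|^q\le C\sum\E|d_j|^q$ for martingale differences \cite{vBE}.
\end{proof}

Define
\[
D(n)=\int\E[X_n^{\delta_0}]^q,\qquad\omega_\ell(i)=\int\E[P_iX_\ell^{\one}]^q,\qquad\cE_\ell=\sum_{i\ge0}\omega_\ell(i).
\]
By Jensen's inequality, $D(n)$ also bounds $\int\E[X_n^\nu]^q$ for every probability measure $\nu$.

\begin{lemma}\label{lem:crit}
There is $c_0>0$, locally uniform in $\b$, with the following property. If $\cE_\ell<c_0$ for some integer $\ell$, then $D(n)\le C(1+n)^{-\gamma}$ and $Z_t(0)$ is bounded in $L^q$. Moreover, if $q<p$, then $\cE_\ell\to0$ as $\ell\to\infty$.
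\end{lemma}
\begin{proof}
For $n>\ell$, write $[X_n^{\delta_0}](z)=\la\delta_0,\cZ_{0,n-\ell}k_z\ra$ with $k_z=\cZ_{n-\ell,n}e_z$. By time reversal, $k_z$ is a translate of a copy of $X_\ell^{e_0}$. Also $e_0\le C\sum_we^{-|w|}\one_w$. Apply \eqref{mart} conditionally on $k_z$, and integrate in $z$. The mean term is absorbed by the term $j=0$, and we get
\[
D(n)\le C_0\sum_{j<n-\ell}D(j)\,\omega_\ell(n-\ell-1-j).
\]
Take $c_0=2^{-\gamma-1}/C_0$. Summing over $n$ gives $\sum_nD(n)<\infty$. Now split the sum at $j=n/2$, and use $\omega_\ell(i)\le C_\ell(1+i)^{-\gamma}$. For large $n$ this gives $n^\gamma D(n)\le\frac12\max_{j<n}j^\gamma D(j)+C$. The bound on $D$ follows. Then \eqref{mart} with $k=1$ bounds $Z_t(0)$ in $L^q$.

Suppose that $q<p$. By Lemma~\ref{lem:attempt} and the Markov property, for all $\delta,y>0$,
\[
\P(m(X_\ell)\ge\delta,\ M_\ell\le y)\le C_{\delta,y}\,\P\big(\sup\nolimits_{t\ge\ell}M_t-M_\ell\ge1\big)\longrightarrow0.
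\]
So $m(X_\ell)\to0$ in probability. Also $M_\ell^q$ is uniformly integrable, and
\[
\omega_\ell(i)\le C\min\big(\E[M_\ell\,m(X_\ell)^{q-1}],\ (1+i)^{-\gamma}\E M_\ell^q\big).
\]
Dominated convergence gives $\cE_\ell\to0$.
\end{proof}

From now until the appendix, $\b\in[\bL,\b_c)$. So $1+2/d<p\le2$ by Theorem~\ref{th:p}, and we always take $q\in(1+2/d,p)$. The two lemmas give, for $|k|\le1$, integers $\ell\ge1$ and $T\ge\ell+1$,
\begin{equation}\label{rate}
\E\big|\la\delta_x,(\cZ_{0,T}-\cZ_{0,\ell}P_{T-\ell})k\ra\big|^q\le C\ell^{1-\gamma}.
\end{equation}
In particular, $\E|Z(x)-Z_\ell(x)|^q\le C\ell^{1-\gamma}$.

We call a quantity \emph{negligible} if it decays faster than every power of the large parameter at hand. We will often discard paths that travel a distance $\sqrt t\,R^\eta$ within time $t$. Their contribution is negligible in $L^1$, and hence in $L^q$ by interpolation.

\subsection{The intensity of the limiting noise}
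Put $W=\la\phi,Z\ra$ and $I_K=\int_{B_K}Z$. Define
\[
S(a,K)=\tfrac12\b^2a^2\,\E[W^2e^{-aI_K}],\qquad
\varrho(a)=\begin{cases}a^p&\text{if }p<2,\\ \frac2{d+2}a^2\log(1/a)&\text{if }p=2.\end{cases}
\]
Note that $S$ decreases in $K$, and that $I_K\ge cW$ for $K\ge K_0$.

\begin{proposition}\label{prop:sigma}
There is $\sigma\in(0,\infty)$ such that
\[
\lim_{K\to\infty}\limsup_{a\to0}\frac{S(a,K)}{\varrho(a)}=\sigma=\lim_{\delta\to0}\liminf_{a\to0}\frac{S(a,a^{-\delta})}{\varrho(a)}.
\]
\end{proposition}
\begin{proof}
Define $\sigma$ by the first equality. It is finite by \eqref{tail}. By monotonicity, the second limit is at most $\sigma$.

\emph{The case $p=2$.} By Theorem~\ref{th:tail}, $\P(W>u)\sim c_Wu^{-2}$. So $\E[W^2;W\le u]\sim2c_W\log u$, and $\sigma\le(d+2)\b^2c_W/2$. With $u=a^{-1}K^{-d}$ and $\eta>0$, \eqref{tail} gives
\[
e^\eta\,\E[W^2e^{-aI_K}]\ge\E[W^2;W\le u]-u^2\,\P(aI_K>\eta)\ge\E[W^2;W\le u]-C\eta^{-2}.
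\]
Taking $K=a^{-\delta}$ shows that both limits equal $(d+2)\b^2c_W/2$.

\emph{The case $p<2$. Step 1: two formulas.} Let $\Psi(\mu)=\E e^{-\la\mu,Z\ra}-1+|\mu|$ and $\mu_s=P_s\mu$. Put
\[
\Sigma(\mu,y)=\tfrac12\b^2\,\E\big[\la\phi_y\mu,Z\ra^2e^{-\la\mu,Z\ra}\big].
\]
By \eqref{tail}, $\Sigma(\mu,y)\le C\la\phi_y,\mu\ra^p$, and the same bound holds with $Z_t$ in place of $Z$. Apply It\^o's formula to the reversed martingale $s\mapsto\la\mu_s,\cZ_{s,t}1\ra$, and let $t\to\infty$. Dominated convergence applies because $p>1+2/d$. We obtain
\begin{equation}\label{Psi1}
\Psi(\mu)=e^{-|\mu|}-1+|\mu|+\int_0^\infty\!\!\int\Sigma(\mu_s,y)\dd y\dd s.
\end{equation}
On the other hand, $\Psi(\mu)=\int_0^\infty e^{-v}vG(\mu/v)\dd v$. Use \eqref{Gh} with $k=3$ when $v\ge C_\eta|\mu|$, and $vG(\mu/v)\le|\mu|$ otherwise. This gives
\begin{equation}\label{Psi2}
\big|\Psi(\mu)-\Gamma(2-p)\hh(\mu)\big|\le C\eta\hh(\mu)+C_\eta|\mu|^2.
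\end{equation}
Let $\mu=a1_{B_K}$, fix $t\in(0,1)$, and set
\[
J(a,K)=\frac{\Psi(\mu)-\Psi(\mu_{tK^2})}{a^pK^{d+2}}=\frac1{a^pK^{d+2}}\int_0^{tK^2}\!\!\int\Sigma(\mu_s,y)\dd y\dd s.
\]
By \eqref{Psi2}, $J(0,K)=\lim_{a\to0}J(a,K)$ exists. By \eqref{Psi1} and \eqref{Psi2}, $\hh(P_s1_{B_K})\le CK^{d+2}$ for all $s\ge0$. Fix $0<\delta\le(2-p)/d$. For $K=a^{-\delta}$ we have $|\mu|^2=o(a^pK^{d+2})$. So \eqref{Psi2} also gives
\begin{equation}\label{JJ}
J(a,a^{-\delta})-J(0,a^{-\delta})\longrightarrow0\qquad(a\to0).
\end{equation}

\emph{Step 2: the second limit is at least $\sigma$.} Fix $K$, and let $y\in B_K$ and $s\le tK^2$. Let $g(s,y)$ be the infimum of $P_s1_{B_K}$ on $B(y,K_0)$. Put $w=\la\phi_y\mu_s,Z\ra$, and let $Y$ be the part of $\la\mu_s,Z\ra$ that comes from outside $B(y,K')$, where $K'\ge K_0$. Since $\mu_s\le a$,
\[
\Sigma(\mu_s,y)\ge g(s,y)^2S(a,K')-C\,\E\big[(w\wedge1)^2(Y\wedge1)\big].
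\]
The last expectation is at most $\eta\E(w\wedge1)^2+\P(Y>\eta)\le Ca^p(\eta+o_{K'}(1)\eta^{-p})$, uniformly in $(s,y)$. Take the upper limit as $a\to0$, and then let $K'\to\infty$, $\eta\to0$ and $K\to\infty$. We get
\[
\liminf_{K\to\infty}J(0,K)\ge\sigma\int_0^t\!\!\int_{B_1}(P_s1_{B_1})^2=\sigma|B_1|\,t\,(1-o_t(1)).
\]

In the other direction, fix $\eta>0$ and take $t$ small. If $y\in B_{(1-2\eta)K}$ and $s\le tK^2$, then $\mu_s\ge(1-\eta)a$ on $B(y,\eta K)$. The other values of $y$ contribute at most $C\eta t$ to $J$. So, for large $K$,
\[
J(a,K)\le|B_1|\,t\,(1-\eta)^{-2}a^{-p}S\big((1-\eta)a,\eta K\big)+C\eta t.
\]
Take $K=a^{-\delta}$ and compare the two bounds through \eqref{JJ}. Letting $t\to0$ and then $\eta\to0$ gives $\liminf_{a\to0}a^{-p}S(a,a^{-\delta/2})\ge\sigma$.

\emph{Step 3: $\sigma>0$.} Keep $\mu=a1_{B_K}$ and $K=a^{-\delta}$. If $\sigma=0$, then $a^{-p}\Sigma(\mu_{K^2s},Ky)\to0$ for all $s>0$ and $y$. This function is dominated by $C(P_s1_{B_2}(y))^p$. So \eqref{Psi1} would give $\Psi(\mu)=o(a^pK^{d+2})$. We show that in fact $\Psi(\mu)\ge ca^pK^{d+2}$. Consider
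\[
A=\sum_{K^2\le n\le2K^2}\ \sum_{|z|\le K}\big(X_n^\mu(C_z)-1\big)_+.
\]
Only times after $\tau_1$ contribute, and $(x-1)_+\le x^q$. The Markov property and $\sum_nD(n)<\infty$ give $\E A\le C\,\P(\tau_1<\infty)\le C\Psi(\mu)$.

Let $\ell=\lfloor K\rfloor$. By time reversal and Jensen's inequality, the mean of each term of $A$ is at least $\E(a\la X_\ell^{\one_z},P_{n-\ell}1_{B_K}\ra-1)_+$. We have $P_{n-\ell}1_{B_K}\ge c$ on $B(z,K)$. So the pairing is at least $c(M_\infty^{\one_z}-Y')$, where
\[
Y'=|M_\infty^{\one_z}-M_\ell^{\one_z}|+X_\ell^{\one_z}(B(z,K)^c),\qquad\E Y'^q\le CK^{1-\gamma}
\]
by \eqref{rate}. Since $(x-y-1)_+\ge(x-2)_+-y^q$, each term has mean at least $2G(ca\one/2)-Ca^qK^{1-\gamma}$. For $q$ close to $p$ this is at least $ca^p$. Hence $\E A\ge ca^pK^{d+2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:she}}
Put $R=1/\e$ and $a=\lambda_\e R^{-d}$, so that $R^{d+2}\varrho(a)\to1$. For a function $f$, write $f_R=f(\cdot/R)$. Take finitely many triples $(t_i,f^i,u_0^i)$ with $f^i\ge0$ and $u_0^i\ge0$. Let $u_s^i=u_{0,R}^i\cZ_{0,s}$ be the microscopic solutions, and let $\bar u^i$ be the heat flow of $u_0^i$. Define
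\[
\cN_s=a\sum_i\big\la P_{(R^2t_i-s)_+}f_R^i,\ u^i_{s\wedge R^2t_i}\big\ra,\qquad
Y_s=a\sum_{i:\,R^2t_i>s}\big(P_{R^2t_i-s}f_R^i\big)\,u_s^i.
\]
Then $N_s=\cN_s-\E\cN_s$ is a martingale. Its final value $N$ is the sum of the left-hand sides of \eqref{main} over the triples. Its bracket is $\b^2\iint w^2\dd y\dd s$, where $w=w(s,y)=\la\phi_y,Y_s\ra$. We will prove that
\begin{equation}\label{goal}
\log\E e^{-N}\longrightarrow\sigma\int_0^\infty\!\!\int F^p,\qquad
F(s,x)=\sum_{i:\,t_i>s}P_{t_i-s}f^i(x)\,\bar u^i(s,x).
\end{equation}

This implies the theorem. Replacing $f^i$ by $\theta_if^i$, we get convergence of the joint Laplace transforms on the positive orthant. Since the variables are centered, bounded Laplace transforms give tightness. Their values on the orthant then identify the limit. Signed $f$ and $u_0$ follow by linearity.

Let $\tilde\E_s$ be the expectation with density $e^{-\cN_s}/\E e^{-\cN_s}$. It\^o's formula gives
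\begin{equation}\label{ito}
\log\E e^{-N_t}=\frac{\b^2}2\int_0^t\!\!\int\tilde\E_s[w(s,y)^2]\dd y\dd s.
\end{equation}
We will split $\cN_s=\cN'+\cN''$ according to a property of the path. For any such splitting and any $k>0$, FKG and Jensen's inequality give
\begin{equation}\label{split}
\E e^{-k\cN_s}\le\E e^{-k\cN'}\le e^{k\E\cN''}\,\E e^{-k\cN_s}.
\end{equation}

\emph{Step 1: domination.} Take $\cN''=\int_{B(y,K_0)}Y_s$. It is at least $cw$, and its mean is $O(a)$. So $w^2e^{-\cN''}\le C(w\wedge1)^2$. Now $(w\wedge1)^2$ is increasing in the noise and $e^{-\cN'}$ is decreasing. By FKG, \eqref{split} and \eqref{tail},
\[
\tilde\E_s[w^2]\le C\,\E(w\wedge1)^2\le C\varrho(a)\,g(s/R^2,y/R)^q,\qquad
g(s,x)=\sum_{i:\,t_i>s}P_{t_i-s}1_{B_C}(x).
\]
The function $g^q$ is integrable. Applying this with $kf^i$ in place of $f^i$, we get $\sup_{s,R}\E e^{-kN_s}<\infty$ for every $k$. By \eqref{split}, whenever $\E\cN''\le1$,
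\begin{equation}\label{density}
e^{-\cN'}/\E e^{-\cN_s}\ \text{ is bounded in every }L^k.
\end{equation}
By dominated convergence, \eqref{goal} now follows from a pointwise limit. Fix $s_0>0$ different from all $t_i$, and fix $x_0$. Put $s=R^2s_0$, $y=Rx_0$ and $F=F(s_0,x_0)$. We must show that
\begin{equation}\label{point}
\tfrac12\b^2\,\tilde\E_s[w^2]/\varrho(a)\longrightarrow\sigma F^p.
\end{equation}
If $F=0$ then $w=0$, so assume $F>0$.

\emph{Step 2: local approximations.} In this step and the next, $Z$ denotes the infinite-horizon partition function run backwards from time $s$ and centered at $y$. We define $W$ and $I_K$ from it. There is $\eta_0>0$ such that, for all $q$ close to $p$,
\begin{equation}\label{approx}
\|Y_s(y+x)-aFZ(x)\|_q\le CaR^{-\eta_0},\qquad|x|\le R^{1/2}.
\end{equation}
Indeed, by \eqref{rate} we may remove the noise before time $s-\lfloor R\rfloor$, both in $u_s^i$ and in $Z$. Over the remaining time we may keep only the paths that stay within $R^{3/4}$ of $y$. In that region, the heat flows of $u^i_{0,R}$ and $f^i_R$ are constant up to $O(R^{-1/4})$.

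Let $K=a^{-\delta}$, with $\delta$ so small that $K^d\le R^{\eta_0/2}$ and $K\le R^{1/2}$. Let $\cG$ be generated by the noise in $[s-K,s]\times B(y,K/2)$. Let $Z^\circ$ be the backward partition function of horizon $\lfloor K\rfloor$, restricted to paths that stay in $B(y,K/4)$. It is $\cG$-measurable. For $x$ in a fixed ball, \eqref{rate} gives
\begin{equation}\label{approx2}
\|Z(x)-Z^\circ(x)\|_q^q\le CK^{1-\gamma}.
\end{equation}
From now on, $\cN''$ is the contribution of the paths that enter $B(y,K/2+K_0)$ during $[s-K,s]$, and $\cN'=\cN_s-\cN''$. Then $\cN'$ is independent of $\cG$. For fixed $K_1$ and large $R$,
\begin{equation}\label{hit}
\int_{B(y,K_1)}Y_s\le\cN''\le\int_{B(y,K)}Y_s+(\text{a term with negligible mean}).
\end{equation}
In particular, $\E\cN''=O(aK^d)\to0$.

Put $\Lambda=(\log R)^2$ and $\theta(v)=(v\wedge\Lambda)^2$. As in Step 1, the event $\{w>\Lambda\}$ contributes negligibly to $\tilde\E_s[w^2]$. Likewise, $\{aFW>\Lambda\}$ contributes negligibly to $S(aF,\cdot)$. For nonnegative arguments,
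\[
|\theta(v)e^{-A}-\theta(v')e^{-A'}|\le C\Lambda^2(v+v')^{q-1}\big(|v-v'|+|A-A'|\big).
\]
So, by H\"older's inequality, a substitution based on \eqref{approx} or \eqref{approx2} in an expression $\theta(v)e^{-A}$ costs at most $a^{q+\eta}$ in $L^1$. Here $\eta>0$ stays fixed as $q\uparrow p$, so the cost is $O(a^{p+\eta'})$ for some $\eta'>0$. These expressions are bounded by $\Lambda^2$. By \eqref{density} and H\"older's inequality with $k$ large, the cost is still $o(a^p)$ after inserting one of the densities in \eqref{density}.

\emph{Step 3: matching bounds.} Put $w^\circ=aF\la\phi,Z^\circ\ra$ and $A^\circ=aF\int_{B_{K_1}}Z^\circ$. Use the first inequality in \eqref{hit}, then the independence of $\cN'$ and $\cG$, then \eqref{split}. This gives
\[
\tilde\E_s[w^2]\le\E\big[\theta(w^\circ)e^{-A^\circ}\big]\frac{\E e^{-\cN'}}{\E e^{-\cN_s}}+o(a^p)
\le(1+o(1))\frac2{\b^2}S(aF,K_1)+o(a^p).
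\]
For the lower bound, apply FKG conditionally on $\cG$:
\[
\E[e^{-\cN_s}\mid\cG]\ge\E e^{-\cN'}\,\E[e^{-\cN''}\mid\cG]\ge\E e^{-\cN_s}\,\E[e^{-\cN''}\mid\cG].
\]
With the second inequality in \eqref{hit}, this gives
\[
\tilde\E_s[w^2]=\tilde\E_s[\theta(w^\circ)]+o(a^p)\ge\E\big[\theta(w^\circ)e^{-\cN''}\big]+o(a^p)\ge\frac2{\b^2}S(aF,K)+o(a^p).
\]
Let $R\to\infty$, and then $K_1\to\infty$ and $\delta\to0$. Since $\varrho(aF)/\varrho(a)\to F^p$, Proposition~\ref{prop:sigma} gives \eqref{point}.

\emph{The stationary case.} Now $s$ runs from $-\infty$. For fixed $R$, the variable $N_s$ is bounded below, and it tends to $0$ in $L^q$ as $s\to-\infty$ by \eqref{mart}. So \eqref{ito} holds with lower limit $-\infty$. The function $g^q$ is still integrable, because $q>1+2/d$. The rest of the proof is unchanged.\qed

\section{Proofs of the limits for KPZ}\label{sec:kpz}
\subsection{Structure of the proof}
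Fix $t>0$ and $f\in C_c(\R^d)$. Put $T=R^2t$ and $k=u_0(\cdot/R)$. In the stationary case take $T=\infty$ and $k=1$. Let
\[
\cW_s(x)=\la\delta_x,\cZ_{0,s}P_{T-s}k\ra.
\]
By time reversal, $\cW_T$ has the law of $u_\e(t,\cdot/R)$. Also $\cW_0=\bar u(t,\cdot/R)$. Theorem~\ref{th:kpz} follows from Theorem~\ref{th:she}, applied to the test functions $f/\bar u(t,\cdot)$, together with the next estimate.

\begin{proposition}\label{prop:kpz}
For some $\eta>0$,
\[
\E\Big|\Big\la f_R,\ \log\cW_T-\E\log\cW_T-\frac{\cW_T-\cW_0}{\cW_0}\Big\ra\Big|\le CR^{\frac{d+2}p-\eta}.
\]
\end{proposition}

We need two tools. The first is that \emph{all negative moments of $\cW_s(x)$ are bounded}, uniformly in $s,x,R$. Since $\cW_s\ge cZ_s$, it suffices to consider $Z_s(0)$. Its logarithm is a convex function of the noise. By Ehrhard's inequality \cite{Eh}, used as in \cite{PV}, the Gaussian quantile of $\P(\log Z_s(0)\le v)$ is a concave function of $v$. Uniformly in $s$, this probability is at least $3/4$ at $v=\log4$. By weak disorder, it is at most $1/4$ at some fixed $v$. Hence $\log Z_s(0)$ has a uniformly Gaussian lower tail.

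The second tool concerns a field $H$ such that $H(x)$ depends only on the noise in $\R\times B(x,K)$ and $\|H(x)\|_q\le A$. Then
\begin{equation}\label{range}
\|\la g,H-\E H\ra\|_q\le CAK^{d(1-1/q)}\|g\|_{L^q(\R^d)}.
\end{equation}
To see this, cut space into cubes of side $K$, sort them into $4^d$ families of independent cubes, and use the von Bahr--Esseen inequality. Up to negligible errors, $\cW_s$ and $\log\cW_s$ are such fields, with $K=\sqrt s\,R^\eta$. It suffices to discard the paths that travel too far, and to replace $\log$ by $\log(\cdot\vee R^{-1})$.

\subsection{Elements of proof}
We write $A\lesssim B$ if, for each $\eta>0$, we have $A\le CR^\eta B$ once $q$ is close enough to $p$. Fix $0<\delta<1-1/p$. Let $\ell$ be a power of $2$ comparable to $R^{2-2\delta}$, and put $\Delta=\cW_T/\cW_\ell-1$. Then $\E\Delta=0$ and $\log\cW_T=\log\cW_\ell+\log(1+\Delta)$.

\emph{Step 1: the noise up to time $\ell$.} Let $s<\ell$ be dyadic. By \eqref{rate}, H\"older's inequality and the negative moments,
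\[
\|\cW_{2s}-\cW_s\|_q+\|\log\cW_{2s}-\log\cW_s\|_q\lesssim s^{(1-d(p-1)/2)/p}.
\]
By \eqref{range}, each of these increments, centered and tested against $f_R$ or $f_R/\cW_0$, has $L^q$ norm $\lesssim R^{d/p}s^{1/p}$. The increment from time $0$ to time $1$ is handled in the same way. Summing,
\[
\|\la f_R,\log\cW_\ell-\E\log\cW_\ell\ra\|_q+\|\la f_R/\cW_0,\cW_\ell-\cW_0\ra\|_q\lesssim R^{(d+2-2\delta)/p}.
\]

\emph{Step 2: linearization.} We have $|\log(1+\Delta)-\Delta|\le C|\Delta|^q(1+|\log\cW_\ell|+|\log\cW_T|)$. By \eqref{rate} and H\"older's inequality,
\[
\E\la|f_R|,|\log(1+\Delta)-\Delta|\ra\lesssim R^{d-(1-\delta)(d(p-1)-2)}.
\]
Since $1-\delta>1/p$, this exponent is less than $d-(d(p-1)-2)/p=(d+2)/p$.

\emph{Step 3: replacing the denominator.} What remains is
\[
\la f_R,\Delta\ra-\la f_R/\cW_0,\cW_T-\cW_\ell\ra=\la\nu,(\cZ_{\ell,T}-P_{T-\ell})k\ra,\qquad
\nu=\int f_R(x)\Big(\frac1{\cW_\ell(x)}-\frac1{\cW_0(x)}\Big)X_\ell^{\delta_x}\dd x.
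\]
The signed measure $\nu$ is independent of the noise after time $\ell$. Apply \eqref{mart} in the reversed time direction, using Fatou's lemma if $T=\infty$. The $q$th moment of the pairing is then at most $C\sum_{j\ge0}\int\E[P_j\nu]^q$. We split this sum at $j_0=\lfloor R^{2-\delta}\rfloor$.

Outside a part of negligible mass, the variation of $\nu$ is at most $R^\eta X_\ell^{|f_R|}$. For $g\ge0$ and $k_z=\cZ_{0,\ell}e_z$, Jensen's inequality gives $[X_\ell^g](z)^q\le\la g^q,k_z\ra|k_z|^{q-1}$. By translation invariance, $\int\E[X_\ell^g]^q\le C\int g^q$. So the terms $j<j_0$ contribute $\lesssim R^{d+2-\delta}$.

For the other terms, restrict $X_\ell^{\delta_x}$ to paths that stay in $B(x,K)$, where $K=\sqrt\ell R^\eta$. Let $Z^\circ(x)$ be its mass. For $|x'-x|\le K$,
\[
|\rho_{j_0}(x'-y)-\rho_{j_0}(x-y)|\le CKj_0^{-1/2}\rho_{2j_0}(x-y).
\]
Also $\cW_\ell=\cW_0Z^\circ(1+O(K/R))$, up to a negligible error. Hence
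\[
\Big\|P_{j_0}\nu(y)-P_{j_0}\Big(\frac{f_R}{\cW_0}(\E Z^\circ-Z^\circ)\Big)(y)\Big\|_q\le CKj_0^{-1/2}P_{2j_0}|f_R|(y).
\]
By \eqref{range}, the second term inside the norm has $L^q$ norm at most $C(Kj_0^{-1/2})^{d(1-1/q)}(P_{j_0}|f_R|^q(y))^{1/q}$. We have $Kj_0^{-1/2}\le CR^{-\delta/2+\eta}$ and $d(1-1/q)\ge1$. So $\|P_{j_0}\nu(y)\|_q\le CR^{-\delta/4}\rho_1(y/R)$. By Minkowski's inequality and $\gamma>1$,
\[
\sum_{j\ge j_0}\int\E[P_j\nu]^q\le CR^{-q\delta/4}\sum_{j\ge0}\int[P_j\rho_1(\cdot/R)]^q\le CR^{d+2-q\delta/4}.
\]
The pairing therefore has $L^q$ norm $\lesssim R^{(d+2-\delta/4)/p}$. Together with Steps 1 and 2, this proves Proposition~\ref{prop:kpz}.\qed

\appendix
\section{The moment exponent}
We start the process from $\mu=\one$. For $r'>r$, put
\[
a_n=\sum_zX_n(C_z)^2,\qquad A_t=\sum_{n\le t}a_n,\qquad
\bar M_t=\sum_{n\le t}M_n,\qquad Y_t=\Big(\sum_{n\le t}\sum_zX_n(C_z)^{r'}\Big)^{1/r'}.
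\]
For $1\le q<r$ we have
\begin{equation}\label{Y}
\|Y_t\|_q\le t^{o(1)}.
\end{equation}
Indeed, Lemma~\ref{lem:many} and \eqref{loctail} control the tail of $Y_t$ up to any fixed power of $t$. Beyond a large power of $t$, use $Y_t\le\bar M_t$ and \eqref{poly} with an exponent in $(q,r)$. If $r'>2$, H\"older's inequality gives
\begin{equation}\label{hold}
A_t\le\bar M_t^{1-\theta}Y_t^{r'\theta},\qquad\theta=1/(r'-1).
\end{equation}
Finally, if $\E M_n^k$ grows exponentially, then $r<k$. Otherwise, interpolating between \eqref{poly} and $\E M_n^{k+1}\le e^{Cn}$ would make it subexponential.

\begin{lemma}\label{lem:open}
If $1+2/d<q<r(\b)\le2$, then $Z_t(0)$ is bounded in $L^q$ at all inverse temperatures in a neighborhood of $\b$.
\end{lemma}
\begin{proof}
We have $\|A_t^{1/2}\|_q\le t^{o(1)}$. If $r<2$, this follows from \eqref{Y}, because $A_t^{1/2}\le Y_t$ for $r'\le2$. If $r=2$, it follows from \eqref{Y}, \eqref{hold} and \eqref{poly} by letting $r'\downarrow2$.

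The conditional variance of $M_{n+1}-M_n$ is at most $Ca_n$. So Burkholder's inequality gives $\|M_t\|_q\le t^{o(1)}$. By concavity, some $n\le t$ satisfies $\E a_n^{q/2}\le t^{-q/2+o(1)}$. H\"older's inequality then gives
\[
\omega_n(i)\le C\,\E[M_n^{2-q}a_n^{q-1}]\le t^{1-q+o(1)}.
\]
We also have $\omega_n(i)\le t^{o(1)}(1+i)^{-\gamma}$. Splitting the sum over $i$ at $t^{(q-1)/2}$ shows that $\cE_n\to0$ as $t\to\infty$. For fixed $n$, the quantity $\cE_n$ is continuous in $\b$, by dominated convergence. Lemma~\ref{lem:crit} concludes the proof.
\end{proof}

\begin{lemma}\label{lem:two}
We have $r(\bL)=2$, and $r(\b)<2$ for $\b>\bL$.
\end{lemma}
\begin{proof}
Let $H=\Delta+\b^2V$ and $\mathsf K_\lambda=V^{1/2}(\lambda-\Delta)^{-1}V^{1/2}$. Let $g$ be the density of the difference of two independent uniform points of $C_0$. The Feynman--Kac formula gives
\[
\E\iint\psi(x-y)X_t(\mathrm dx)X_t(\mathrm dy)=\la g,e^{tH}\psi\ra.
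\]
The compact operator $\mathsf K_0$ has a normalized top eigenfunction $\chi$ with $0\le\chi\le CV^{1/2}$. Expanding the second moment in powers of $\b^2$ shows that $\bL^2\|\mathsf K_0\|=1$. For $\b>\bL$, the operator $H$ has a positive eigenvalue. Then $\E M_n^2$ grows exponentially, and $r<2$.

Let $\b=\bL$. Then $H\le0$, so $\E M_t^2\le C(1+t)$. By the remark after Lemma~\ref{lem:attempt}, $r\ge2$. For $\lambda\in(0,1)$, positivity of the kernels and Cauchy--Schwarz give
\[
\sum_ne^{-\lambda n}\E a_n\ge c\la g,(\lambda-H)^{-1}V\ra\ge c\la\chi,(1-\b^2\mathsf K_\lambda)^{-1}\chi\ra\ge\frac c{\la\chi,(\mathsf K_0-\mathsf K_\lambda)\chi\ra}.
\]
In Fourier variables, $(-\Delta)^{-1}-(\lambda-\Delta)^{-1}$ is multiplication by $\lambda|k|^{-2}(|k|^2+\lambda)^{-1}$. So the denominator is $O(\lambda^{1/2})$ for $d=3$, and $O(\lambda\log(2/\lambda))$ for $d\ge4$. Hence the exponent $\alpha=\limsup_t\log\E A_t/\log t$ is at least $1/2$ for $d=3$, and at least $1$ for $d\ge4$.

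Suppose that $r>2$. Apply H\"older's inequality to \eqref{hold}, with $Y_t$ in $L^q$ and $\bar M_t$ in $L^s$. As $r'\downarrow r$ and $q\uparrow r$, we have $s\downarrow1$, and $\|\bar M_t\|_s\le Ct^{1+C(s-1)}$ by interpolation. With \eqref{Y}, this gives $\alpha\le1-1/(r-1)$. That is impossible for $d\ge4$. For $d=3$ it forces $r\ge3$.

For $d=3$ we use the Efimov effect, in the following form \cite{So}. Consider three particles in $\R^3$ with bounded, nonpositive, compactly supported pair potentials. Suppose that each two-body operator is nonnegative and has a zero-energy resonance. Then the three-body operator, with the center of mass removed, has infinitely many negative eigenvalues.

Here $-H\ge0$, and $-H$ has a resonance because $\la\chi,V^{1/2}\ra>0$. So $\frac12\sum_{i\le3}\Delta_i+\b^2\sum_{i<j}V(x_i-x_j)$ has a positive top eigenvalue in relative coordinates, with a bounded positive eigenfunction. By the Feynman--Kac formula, $\E M_n^3$ grows exponentially. Hence $r<3$, a contradiction.
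\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:p}]
By Lemmas~\ref{lem:open} and~\ref{lem:two}, weak disorder holds in a neighborhood of $\bL$. So $\bL<\b_c$. By Proposition~\ref{prop:order}, $p=r\ge1+2/d$ on $(0,\b_c)$, and in particular $p(\bL)=2$.

For $\b'<\b$, the partition function at $\b'$ is the image of the one at $\b$ under the Ornstein--Uhlenbeck operator with correlation $\b'/\b$. By Nelson's theorem \cite{Ne}, this operator contracts $L^q$ into $L^{q'}$ when $\b'^2(q'-1)=\b^2(q-1)$. So $\b^2(p(\b)-1)$ is nonincreasing. It follows that $\b_c^2\le\frac d2\bL^2$, that $p$ is strictly decreasing on $(0,\b_c)$, and that $p>1+2/d$ there.

For each $u$, the probability $\pi(u)$ is lower semicontinuous in $\b$. So $r$ is upper semicontinuous. On $[\bL,\b_c)$, Lemma~\ref{lem:open} shows that $p=r$ is also lower semicontinuous. Finally, $r(\b_c)<2$, and Lemma~\ref{lem:open} rules out $r(\b_c)>1+2/d$. Therefore $\lim_{\b\uparrow\b_c}p(\b)\le r(\b_c)\le1+2/d$.
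\end{proof}

\end{document}
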